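# Cryo-EM reconstruction in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a three-dimensional density can be reconstructed from noisy tomographic projections in unknown orientations, with time and sample size polynomial in the resolution. The density is an arbitrary square-integrable function on a ball, subject to an inverse-polynomially small random perturbation. For uniform orientations the algorithm uses three moments and has the optimal dependence $\sigma^6$ on the noise level. A second polynomial algorithm allows an unknown orientation distribution and a mixture of many molecules. We also prove that, in the band-limited shell model, four shells suffice for the first three moments to determine a generic molecule uniquely up to $O(3)$.

## 1. Introduction

### 1.1 Models

Let $g\in SO(3)$ have columns $g_1,g_2,g_3$. Let $H_l$ be the space of real spherical harmonics of degree $l$.

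**Ball model.** A molecule is a real function $f\in L^2(\mathbb B)$, where $\mathbb B$ is the unit ball of $\mathbb R^3$. An image is
$$Y(z)=\int f(z_1g_1+z_2g_2+tg_3)\,dt+\sigma\, w(z),$$
where $g$ is random and unobserved, $w$ is white noise on the unit disc, and $\sigma$ is known. Images are independent and identically distributed.

Let $f_{\le N}$ be the orthogonal projection of $f$ onto polynomials of degree at most $N$. It has about $N^3/6$ coefficients and represents $f$ at resolution about $1/N$. We call $f$ *$\delta$-smoothed* if $f=f_0+\delta\gamma$, where $f_0$ is arbitrary with $\|f_0\|\le1$, and $\gamma$ is a standard Gaussian vector in this polynomial space. No band limit is imposed on $f_0$.

**Shell model** [2, 7]. Fix a band limit $N$ and counts $S_0,\dots,S_N$. A molecule is a list of functions $F_s\in\bigoplus_{l:\,S_l\ge s}H_l$ on the sphere. An image consists of the functions $\phi\mapsto F_s(g_1\cos\phi+g_2\sin\phi)$ plus white noise of level $\sigma$. Physically, $F_s^{\rm even}+iF_s^{\rm odd}$ is the $s$-th radial component of the Fourier transform. Smoothing adds independent $N(0,\delta^2)$ variables to all coefficients of an arbitrary list of norm at most 1.

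In both models a molecule can be identified only up to $O(3)$. We write $\operatorname{dist}$ for the $L^2$ distance between $O(3)$-orbits.

### 1.2 Previous results

Kam [9] proposed reconstruction from low-order moments under uniform orientations. Bandeira et al. [2] showed that, in fixed dimension and as $\sigma\to\infty$, the lowest identifying moment governs the sample complexity. They conjectured that three moments leave finitely many candidates once there are two shells. Fan, Lederman, Sun, Wang and Xu [7] proved this when all $S_l\ge4$. They left the high- and infinite-dimensional theory open.

Edidin and Satriano [6] posed the problem of proving uniqueness. Balanov et al. [1] recently proved it, constructively, when $S_l-S_{l+2}\ge3$ for all $l$. This needs more than $3N/2$ shells and excludes equal shell counts for $N\ge2$. They also credit an earlier construction that needs a full-rank condition on the concatenated harmonic blocks of each parity. These results do not bound the sample size in terms of the resolution.

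For the *unprojected* problem, Liu and Moitra [11] gave a smoothed algorithm with quasi-polynomial complexity $(N/\delta)^{O(\log N)}(\sigma/\varepsilon)^{O(1)}$, even for one shell. They call an efficient algorithm for cryo-EM "one of the major goals of the orbit retrieval literature".

Other recovery theorems assume a known non-uniform distribution [13], two data sets of which one is uniform [10], or a sparse molecule [3]. To my knowledge, no high-noise sample bound polynomial in the resolution was known for either model above.

### 1.3 New results

Below, $\delta,\beta,\varepsilon\in(0,1)$, and $N$ exceeds an absolute constant. Running time counts arithmetic operations on real numbers.

**Theorem A (optimal noise dependence).** Let $f$ be $\delta$-smoothed in the ball model, and let $g$ be uniform. Put $Z=N/(\delta\beta)$. There are an absolute constant $C$ and an algorithm which, from
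$$n_{\rm im}=\big\lceil Z^C(1+\sigma^6)/\varepsilon^2\big\rceil$$
images and in time $Z^Cn_{\rm im}$, returns $\hat f$ with $\operatorname{dist}(\hat f,f_{\le N})\le\varepsilon$ with probability at least $1-\beta$. It uses only moments of order at most three. No estimator achieves a smaller power of $\sigma$.

Now suppose there are $K$ molecules. Each image shows molecule $a$ in orientation $g$, where $(a,g)$ has an arbitrary unknown law, which may depend on the molecules. Choose $x$ uniformly on the unit circle of the plane spanned by $g_1,g_2$. Let $\nu$ be the law of $(a,x)$. We say that the data have *coverage $\lambda$* if $\nu(\{a\}\times A)\ge\lambda|A|$ for all $a$ and all Borel $A\subset S^2$, where $|A|$ is normalized area.

This says that there is no missing cone. It permits singular orientation laws, such as viewing directions uniform on one great circle.

**Theorem B (unknown orientation law and heterogeneity).** Suppose that $K\le\sqrt N$ molecules are independently $\delta$-smoothed, that $K$ is known, and that the coverage is at least $\lambda$.

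1. In the ball model, put $Z=N/(\delta\beta\lambda)$. With probability at least $1-\beta$, every $f^{(a)}_{\le N}$ can be recovered to distance $\varepsilon$, up to relabelling, using $Z^C(1+\sigma^{32})/\varepsilon^2$ images and operations.
2. Fix $\eta\in(0,1]$. The same holds in the shell model with all $S_l=S\ge N^\eta$. Here $Z=NS/(\delta\beta\lambda)$, the exponent $32$ becomes $8\lceil6/\eta\rceil$, and the constants depend on $\eta$.

**Theorem C (uniqueness with four shells).** Consider the shell model with uniform orientations, any band limit $N\ge1$, and all $S_l\ge4$. Outside a proper algebraic set, a molecule is determined up to $O(3)$ by the first three moments of its images.

Theorem C turns the finite list of [7] into a single $O(3)$-orbit, under the same hypothesis. Its proof also settles the three-shell case of the conjecture of [2].

The exponents $C$ and $32$ are not optimized. As in [1, 2, 7], we do not model in-plane shifts or the contrast transfer function. Smoothing removes exact symmetries and moves the centre of mass slightly off the origin, and the proof of Theorem A uses this.

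### 1.4 Method

Frequency marching solves for high frequencies using lower ones. Each stage can lose a polynomial factor, which is why [11] is quasi-polynomial. We instead recover the *operators of multiplication by the three coordinates*, in an unknown basis. These operators determine that basis with only one polynomial loss.

The other main ingredient is Proposition 5: products of a bounded number of smoothed functions span a full polynomial space, with polynomial conditioning.

Polynomial moments of projections were used for unknown orientations by Goncharov [8]. Lemma 1 is classical (see [12]). Combining determinants with the Carbery–Wright inequality follows [11].

## 2. Preliminaries

### 2.1 Conventions

The constants $C,c>0$ may change from line to line. In Theorem B(2) they, and the lower bound on $N$, may depend on $\eta$. "With high probability" (whp) means with probability at least $1-Z^{-5}$. We intersect only $O(N^2)$ such events. One of them is that the molecules have norm at most $Z^C$.

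A linear map $A$ is *well conditioned* if $Z^{-C}\|h\|\le\|Ah\|\le Z^C\|h\|$ for all $h$. Vectors $v_\tau$ *span well* if $h\mapsto(\langle h,v_\tau\rangle)_\tau$ is well conditioned.

A computation is *stable* if an input error $\xi\le Z^{-C}$ leaves the output within $Z^C\xi$ of a valid exact output. By standard matrix perturbation theory [14], the following are stable:

- products of matrices of norm at most $Z^C$;
- well-conditioned least-squares problems and matrix square roots;
- spectral projections across a gap of at least $Z^{-C}$;
- recovery of a well-conditioned $A$ from $AA^T$, up to a right orthogonal factor.

A bounded number of successive stable stages is stable. We therefore describe the algorithms with exact moments and check the stability of each stage.

### 2.2 Harmonics

The sphere carries its uniform probability measure. Let $\Pi_l$ be the projection onto $H_l$. Its kernel is $(2l+1)P_l(x\cdot y)$, where $P_l$ is the Legendre polynomial. Put
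$$\mathcal P_n=\bigoplus_{l\le n,\ l\equiv n\ (2)}H_l,\qquad W_n=\bigoplus_{l\le n}H_l .$$
Then $\mathcal P_a\mathcal P_b\subset\mathcal P_{a+b}$, and $\|p\|_\infty\le(n+1)\|p\|$ on $W_n$. All congruences below are modulo 2.

Let $J(i,j,l)=\frac12\int_{-1}^1P_iP_jP_l$. It vanishes unless $i+j+l=2s$ is even and the triangle inequalities hold. In that case Adams' classical formula reads
$$J=\frac{\alpha_{s-i}\,\alpha_{s-j}\,\alpha_{s-l}}{(2s+1)\,\alpha_s},\qquad \alpha_m=4^{-m}\binom{2m}{m}\asymp(m+1)^{-1/2}.$$
Hence
$$J(i,j,l)\asymp\big[(i+j+l+1)(i+j-l+1)(i-j+l+1)(-i+j+l+1)\big]^{-1/2}.\tag{1}$$
In particular, a nonzero $J$ with indices $O(N)$ is at least $cN^{-2}$. Also $\sum_j(2j+1)J(i,j,l)=1$.

For orthonormal bases $(e)$ of $H_i$ and $(e')$ of $H_j$, the addition theorem gives
$$\sum_{e,e'}\langle h,ee'\rangle^2=(2i+1)(2j+1)\sum_lJ(i,j,l)\,\|\Pi_lh\|^2 .\tag{2}$$

### 2.3 From the ball to the sphere

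In the ball model, define
$$p_n=\sqrt{\tfrac{2n+3}{4\pi}}\,P_{n+1}',\qquad F_n(x)=\int_{\mathbb B}f(y)\,p_n(x\cdot y)\,dy\quad(x\in S^2).$$

**Lemma 1.** The map $f_{\le N}\mapsto(F_0,\dots,F_N)$ is an $O(3)$-equivariant isometry onto $\mathcal P_0\oplus\dots\oplus\mathcal P_N$.

*Proof.* The polynomial $P'_{n+1}=\sum_{l\le n,\,l\equiv n}(2l+1)P_l$ gives the reproducing kernel of $\mathcal P_n$. It is also the degree-$n$ orthogonal polynomial for the weight $1-t^2$, with squared norm $4P'_{n+1}(1)/(2n+3)$.

The slice $\mathbb B\cap\{x\cdot y=t\}$ has area $\pi(1-t^2)$. The average of a polynomial $q$ over this slice is a polynomial $\bar q(t)$ of no greater degree, and $\bar q(1)=q(x)$. Hence $y\mapsto p_n(x\cdot y)$ is orthogonal to all polynomials of lower degree.

Take $q(y)=p_n(x'\cdot y)$. Then $\bar q$ is orthogonal to lower degrees, so $\bar q=p_n(x\cdot x')\,p_n/p_n(1)$. Therefore
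$$\int_{\mathbb B}p_n(x\cdot y)\,p_m(x'\cdot y)\,dy=\mathbf 1_{n=m}\,P'_{n+1}(x\cdot x').$$
So the adjoint of our map is an isometry from $\bigoplus_{n\le N}\mathcal P_n$ into the polynomials of degree at most $N$. The two spaces have the same dimension. ∎

Thus $F_0,\dots,F_N$ are independent Gaussian vectors with covariance $\delta^2I$. We call $F_n$ a *block* of degree $n$. In the shell model with equal counts, the blocks are the even and odd parts of the shells, which lie in $\mathcal P_N$ and $\mathcal P_{N-1}$.

### 2.4 Estimating moments

For a unit vector $\omega\in\mathbb R^2$, integrate an image against $p_n(\omega\cdot z)$. The result is $F_n(\omega_1g_1+\omega_2g_2)$ plus Gaussian noise of variance at most $N^C\sigma^2$. In the shell model, noisy values of the blocks are read off directly.

The joint noise covariance is known. So the Wick-corrected product of $j=O(1)$ such values is an unbiased estimate of the product of the noiseless values. Its second moment is at most $Z^C(1+\sigma^{2j})$. By Chebyshev's inequality, any $Z^C$ moments of order at most $j$ can be estimated whp to accuracy $\xi$ from
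$$Z^C(1+\sigma^{2j})/\xi^2\tag{3}$$
images.

## 3. Products of smoothed functions

The first lemma converts a weak deterministic rank bound into full smoothed conditioning. In Lemmas 2 and 3, $k$ and $\eta>0$ are fixed. The constants in the conclusions depend on them and on the constants in the hypotheses.

**Lemma 2.** Let $E$ be a Euclidean space of dimension at most $N^3$. Let $\theta_1,\dots,\theta_m$ be independent Gaussian vectors with covariance $\delta^2I$, whose dimensions and means are bounded by $Z^C$. Let $M_j(\theta)$ be matrices with domain $E$, whose entries are homogeneous polynomials of degree $k$, with $\|M_j(\theta)\|\le Z^C\|\theta\|^k$.

Suppose that for each $j$ and each subspace $V\subset E$ there is $\theta^*$, with $\|\theta^*\|\le Z^C$, such that $M_j(\theta^*)|_V$ has at least $\dim V/\Lambda$ singular values above $Z^{-C}$.

If $\Lambda N^\eta\le m\le N$, then whp the matrix $M$ obtained by stacking the $M_j(\theta_j)$ is well conditioned.

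*Proof.* **Anti-concentration.** Let $p=\sum c_\alpha\theta^\alpha$ be homogeneous of degree $q$. The top Hermite component of $p(\theta_j)$ does not depend on the mean of $\theta_j$. With Cauchy–Schwarz, this gives
$$\mathbb E\,p(\theta_j)^2\ge\delta^{2q}\sum\alpha!\,c_\alpha^2\ge(\delta/\|\theta^*\|)^{2q}\,p(\theta^*)^2 .$$
The Carbery–Wright inequality [4, Theorem 8] states that $\Pr\{|p|\le t^q(\mathbb Ep^2)^{1/2}\}\le Cqt$ for a polynomial of degree $q$ in Gaussian variables. Hence
$$\Pr\big\{|p(\theta_j)|\le(t\delta/\|\theta^*\|)^q\,|p(\theta^*)|\big\}\le Cqt.\tag{4}$$

Fix $V$ and put $\rho=\lceil\dim V/\Lambda\rceil$. Compress $M_j(\theta)|_V$ to the top $\rho$ left and right singular vectors at $\theta^*$. Apply (4) to the determinant of this compression, which has degree $k\rho\le kN^3$. We obtain $a=Z^{-C}$ such that, with probability at least $1-Z^{-7}$,
$$\text{the product of the $\rho$ largest singular values of }M_j(\theta_j)|_V\text{ is at least }a^\rho.\tag{5}$$
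By independence, $V$ may depend on $\theta_1,\dots,\theta_{j-1}$. We use (5) at most once for each $j$. We also assume $\|M\|\le Z^C$, which fails with probability at most $Z^{-7}$.

**One round.** Take a subspace $V$ and $m'$ unused matrices, and call their restrictions to $V$ $A_1,\dots,A_{m'}$. Put $\kappa=a/(2Z)$ and
$$B_j=\kappa^2I+\sum_{i\le j}A_i^TA_i .$$
Let $V_j$ be the span of the eigenvectors of $B_j$ with eigenvalue at most $2\kappa^2$. Its dimension is nonincreasing in $j$. Put $V'=V_{m'}$.

The matrix $B_{j-1}^{-1}$ dominates $(2\kappa^2)^{-1}$ times the projection onto $V_{j-1}$. Applying (5) to $V_{j-1}$ gives
$$\frac{\det B_j}{\det B_{j-1}}=\det\big(I+A_jB_{j-1}^{-1}A_j^T\big)\ge\Big(\frac{a^2}{2\kappa^2}\Big)^{\lceil\dim V_{j-1}/\Lambda\rceil}\ge Z^{2\dim V'/\Lambda}.$$
On the other hand, $\det B_{m'}/\det B_0\le Z^{C\dim V}$. Therefore
$$\dim V'\le (C\Lambda/m')\dim V.\tag{6}$$

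If $M$ is well conditioned on $V'$, then it is well conditioned on $V$. To see this, write $h\in V$ as $h'+h''$, with $h'\in V'$ and $h''\perp V'$. The definition of $V'$ gives $\|Mh\|\ge\kappa\|h''\|$. It follows that
$$\|h'\|\le Z^C\|Mh'\|\le Z^C(1+\|M\|/\kappa)\|Mh\|.$$

**Iteration.** Start with $V=E$ and run $R=\lceil6/\eta\rceil+1$ rounds, with $m'=\lfloor m/R\rfloor$. By (6), each round divides the dimension by at least $N^{\eta/2}$. So the last subspace is zero. Since $R$ is constant, going back through the rounds proves the lemma. ∎

The hypothesis of Lemma 2 can be checked using *centred* Gaussians.

**Lemma 3.** Let $\dim E\le N^3$. Take between $N^\eta$ and $N$ disjoint groups of blocks. In each group choose $\dim E$ distinct $k$-element subsets $\tau$. For each $\tau$, let $v_\tau\in E$ be a multilinear function of the blocks in $\tau$, of norm at most $Z^C$.

Suppose that, when the blocks are replaced by independent standard Gaussian vectors:

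- (i) $\mathbb E\,v_\tau v_\tau^T\succeq cI$;
- (ii) for each block $b\in\tau$, the linear map $T_{\tau,b}$ from that block to $v_\tau$, with the other blocks fixed, satisfies $\mathbb E\|T_{\tau,b}\|^4\le\ell:=(\log N)^C$.

Then, for the smoothed blocks, the $v_\tau$ span $E$ well whp.

*Proof.* Fix a group and a subspace $V$ of dimension $r\ge1$, and use standard Gaussian blocks. Choose $r$ of the subsets. Let $w_\tau$ be the projection of $v_\tau$ onto $V$, and put $A=r^{-1}\sum w_\tau w_\tau^T$.

By (i), $\mathbb E\operatorname{tr}A\ge cr$. Conditioning on all but one block gives $\mathbb E\|w_\tau\|^4\le3r^2\ell$. For $\tau\ne\tau'$, integrate first over a block $b\in\tau\setminus\tau'$:
$$\mathbb E\langle w_\tau,w_{\tau'}\rangle^2\le\mathbb E\big[\|T_{\tau,b}\|^2\|w_{\tau'}\|^2\big]\le2r\ell .$$
Hence $\mathbb E\operatorname{tr}A^2\le5r\ell$.

By the Paley–Zygmund inequality, a uniformly chosen eigenvalue of $A$ exceeds $c/2$ with probability at least $c^2/(20\ell)$. Discard the event that the blocks have norm above $Z^C$, which has less than half this probability. Some remaining realization has at least $c^2r/(40\ell)$ eigenvalues above $c/2$.

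Now apply Lemma 2 to the matrices with rows $v_\tau$, one matrix per group, with $\Lambda=O(\ell)$ and $\eta/2$ in place of $\eta$. ∎

Products have little energy near their top degree. To verify (i) and (ii) together, we compensate with weights. For fixed $\alpha\ge0$, let $\mathcal P_n^\alpha$ be $\mathcal P_n$ with squared norm $\sum_l(n-l+1)^{-\alpha}\|\Pi_lh\|^2$.

**Lemma 4.** Let $a,b\asymp N$, and let $G$ be standard Gaussian in $\mathcal P_a$. Define
$$T:\mathcal P_b^\alpha\to\mathcal P_{a+b}^{\alpha+3/2},\qquad Th=N^{-1/4}Gh.$$
Then $\mathbb E\,TT^*\succeq cI$ and $\mathbb E\|T\|^4\le C\log^4N$.

*Proof.* Let $j$ and $l$ denote harmonic degrees in the domain and the target. Put $v=b-j$, $u=a+b-l$, and
$$q(j,l)=\sum_{i\le a,\ i\equiv a}(2i+1)J(i,j,l),\qquad r(j,l)=\frac{(v+1)^\alpha}{(u+1)^{\alpha+3/2}}.$$
By (2), $\mathbb E\,TT^*$ acts on $H_l$, and $\mathbb E\,T^*T$ acts on $H_j$, by the respective scalars
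$$X_l=N^{-1/2}\sum_j(2j+1)\,q(j,l)\,r(j,l),\qquad X_j'=N^{-1/2}\sum_l(2l+1)\,q(j,l)\,r(j,l).$$
Note that $q=0$ unless $v\le u$. Set $u_0=\min(a,b)/4$.

*Terms with $u\le u_0$.* Here $i$ ranges over $[a-(u-v),\,a]$, and $i,j,l\asymp N$. Every factor in (1) except $i+j-l+1$ has order $N$. So $q\asymp N^{-1/2}(u-v+1)^{1/2}$, and
$$X_l\asymp(u+1)^{-\alpha-3/2}\sum_{v\le u,\ v\text{ even}}(u-v+1)^{1/2}(v+1)^\alpha\asymp1 .$$
These terms contribute at most $C\sum_u(u+1)^{-1}\le C\log N$ to $X'_j$.

*Terms with $u>u_0$.* Here $r\le CN^{-3/2}$. Both $\sum_j(2j+1)q$ and $\sum_l(2l+1)q$ are at most $\dim\mathcal P_a\le CN^2$. So these terms contribute $O(1)$ to both scalars.

For a lower bound on $X_l$, keep only the indices of the correct parities with
$$\min(l,a)-\tfrac{u_0}4\le i\le\min(l,a),\qquad (l-a)_++\tfrac{u_0}4\le j\le(l-a)_++\tfrac{u_0}2 .$$
There are at least $cN^2$ such pairs. They satisfy the triangle inequalities, and $i,j,v\ge cN$. Each contributes at least $cN^{-1/2}\cdot N^2\cdot N^{-2}\cdot N^{-3/2}$. Hence $X_l\ge c$.

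Thus $X_l\asymp1$ and $X'_j\le C\log N$ in all cases. For a centred Gaussian $d_1\times d_2$ matrix, Tropp's inequality [15, Theorem 1.5] states that
$$\Pr\{\|T\|\ge t\}\le(d_1+d_2)e^{-t^2/2s},\qquad s=\max(\|\mathbb E\,TT^*\|,\|\mathbb E\,T^*T\|).$$
This gives the fourth-moment bound. ∎

With $K$ molecules, regard a block as one function on $\Omega=\{1,\dots,K\}\times S^2$, and write $\mathbf P_n=(\mathcal P_n)^K$. Set $(k,D)=(4,2N)$ in the ball model. Set $k=\lceil6/\eta\rceil$ and $D=kN-1$ in the shell model.

**Proposition 5.** Each of the following holds whp.

(a) In the ball model with $K=1$, fix $N/40\le n\le N$ and $n<l\le3n/2$. The vectors $\Pi_l(F_tF_u)$ with $t,u\le n$ span $H_l$ well.

(b) In either setting of Theorem B, fix $d\in\{D,D+1\}$. The products of $k$ blocks whose degrees sum to $d$ span $\mathbf P_d$ well.

*Proof.* (a) Split the degrees in $[0.8n,n]$ into groups of $\lceil N^{3/4}\rceil$ consecutive integers. There are at least $cN^{1/4}$ groups. Each contains more than $2l+1$ pairs $t\ne u$ with $t+u\equiv l$. Apply Lemma 3 to $v=N^{-1}\Pi_l(F_tF_u)$.

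Condition (i) follows from (1) and (2), keeping the harmonic degrees $i,j\in[0.75n,0.8n]$. For (ii), we have $\|T_{\tau,b}\|\le\|G\|_\infty/N$, where $G$ is the other block. Each $G(x)$ is Gaussian with variance $O(N^2)$. A $c/N$-net and Bernstein's inequality for polynomials give $\mathbb E\|G\|_\infty^4\le CN^4\log^2N$.

(b) Take $E=(\mathcal P_d^{3(k-1)/2})^K$. Its dimension is $O(N^{5/2})$, and its norm agrees with the $L^2$ norm up to a factor $N^C$. Let $v_\tau$ be $N^{-(k-1)/4}$ times the product of the blocks in $\tau$.

For standard Gaussian blocks, we can write $v_\tau=T_k\cdots T_2G_1$ with any chosen factor in the role of $G_1$. The $T_i$ are independent, and each is a direct sum of $K$ operators from Lemma 4. The direct sum has the same variance bounds, so the conclusions of Lemma 4 hold for it. Conditions (i) and (ii) follow by independence.

It remains to choose the groups. In the ball model, put $s=\lceil N^{0.9}\rceil$. Let group $j$ consist of the degrees $n$ with $js<|n-N/2|\le(j+1)s$, for $(j+1)s\le N/4$. There are at least $cN^{0.1}$ groups. Each has at least $cs^3\ge\dim E$ four-element subsets with sum $d$, with two elements on each side of $N/2$.

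In the shell model, take $s=\lfloor N^{\eta/2}\rfloor$ groups of $s$ shells. For $d=kN$, use the degree-$N$ blocks of any $k$ shells in a group. For $d=kN-1$, replace one of them by the degree-$(N-1)$ block of the same shell. This gives at least $\binom sk\ge cN^3\ge\dim E$ subsets. ∎

## 4. Proof of Theorem A

For $l,s,t,u\le N$, we use the quantities
$$\langle F_s,1\rangle,\qquad\Gamma_l(s,t)=\langle\Pi_lF_s,F_t\rangle,\qquad\Theta_l(s,t,u)=\langle\Pi_lF_s,F_tF_u\rangle .$$
These are image moments. Indeed, two image directions with inner product $\zeta$ correspond to a uniform pair $x,x'\in S^2$ with $x\cdot x'=\zeta$. For such a pair,
$$\mathbb E[h(x)h'(x')]=\sum_lP_l(\zeta)\langle\Pi_lh,h'\rangle .\tag{7}$$
Drawing $\zeta$ uniformly from $[-1,1]$ and weighting by $(2l+1)P_l(\zeta)$ isolates the $l$-th term. By (3), it suffices to recover $F_0,\dots,F_N$ stably from these quantities.

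**The good event.** Fix orthonormal bases of the $H_l$, using $1$ for $H_0$ and $\sqrt3x_i$ for $H_1$. Put
$$L=\lfloor N/30\rfloor,\qquad I_l=\{s:N/2<s\le N,\ s\equiv l\}.$$
For $l\le L$, let $A_l$ be the matrix whose rows are $\Pi_lF_s$, $s\in I_l$.

For $l+2\le L$, the matrix $[A_{l-2}\ A_l\ A_{l+2}]$, with negative indices omitted, has at most $6L$ columns and at least $N/4-1$ rows. Its entries are independent Gaussians of variance $\delta^2$. A given column is within distance $t$ of the span of the others with probability at most $t/\delta$. So these matrices are well conditioned whp.

Write $F_1(x)=b\cdot x$ and $F_2(x)=x^TQx$, with $Q$ symmetric. The determinant of $[b\ \ Qb\ \ Q^2b]$ is a fixed nonzero homogeneous polynomial in $(b,Q)$. By (4), this matrix is also well conditioned whp. Finally, assume Proposition 5(a) for all $n$ and $l$.

**Step 1: factor the second moment.** On $I_l\times I_l$ we have $\Gamma_l=A_lA_l^T$. As in Kam's method, factoring gives $A_l'=A_lO_l$, with $O_l$ an unknown orthogonal matrix. The first moment gives $A_0$, so we take $O_0=1$. After replacing $f$ by a suitable member of its $O(3)$-orbit, we may assume $O_1=I$.

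For a function $h$, let $M(h)$ be the operator of multiplication by $h$, with blocks $M_{lj}(h):H_j\to H_l$. Put $M'_{lj}(h)=O_l^TM_{lj}(h)O_j$.

**Step 2: find two multiplication operators.** For $u\in\{1,2\}$ and $l\le L-2$,
$$\big(\Theta_l(s,t,u)\big)_{s\in I_l,\ t\in I_{l+u}}=\sum_{|j-l|\le u,\ j\equiv l+u}A_l'\,M'_{lj}(F_u)\,A_j'^{\,T}.$$
The sum has at most three terms, and the concatenation of the corresponding $A'_j$ is well conditioned. Multiplying by pseudoinverses on both sides recovers $M'(F_1)$ and $M'(F_2)$ stably, in degrees up to $L-2$.

**Step 3: find multiplication by the coordinates.** The spherical Laplacian $\Delta$ equals $-l(l+1)$ on $H_l$, so it commutes with the $O_l$. The product rule gives
$$[[\Delta,M(h)],M(h')]=2M(\nabla h\cdot\nabla h').$$
For $a\in\mathbb R^3$, the spherical gradients satisfy $\nabla(a\cdot x)\cdot\nabla F_2=2\,Qa\cdot x-2(a\cdot x)F_2$. Hence
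$$M'(Qa\cdot x)=\tfrac14\big[[\Delta,M'(a\cdot x)],M'(F_2)\big]+M'(a\cdot x)\,M'(F_2).$$
Apply this with $a=b$ and then with $a=Qb$. The operators have bandwidth at most two, so the results are known in degrees up to $L-6$.

Since $M'_{10}(a\cdot x)=a/\sqrt3$, we can read off the vectors $b,Qb,Q^2b$. They form a well-conditioned basis. Taking linear combinations gives $M'(x_1),M'(x_2),M'(x_3)$ stably.

**Step 4: find the $O_l$.** Fix $l<L-6$. Put $R_i=M_{l+1,l}(x_i)$ and $R_i'=M'_{l+1,l}(x_i)$. The $R_i$ are explicit matrices. The Legendre recurrence gives
$$\sum_iR_iR_i^T=\gamma_lI,\qquad\gamma_l=\frac{l+1}{2l+3}\ge\frac13 .$$
Since $R_i'=O_{l+1}^TR_iO_l$, we obtain
$$O_{l+1}=\gamma_l^{-1}\sum_{i=1}^3R_i\,O_l\,R_i'^{\,T}.\tag{8}$$

This recursion has order $N$ steps, so we bound its error directly. The block rows $[R_1\,R_2\,R_3]$ and $[R_1'\,R_2'\,R_3']$ both have norm $\sqrt{\gamma_l}$. Suppose each $R_i'$ is known within $\xi$. The operator-norm errors $e_l$ in (8) then satisfy
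$$e_{l+1}\le(1+3\xi)e_l+3\xi,\qquad e_0=0.$$
So $e_l\le(1+3\xi)^l-1\le6N\xi$ whenever $\xi\le1/(3N)$. The whole recursion is therefore one stable stage.

We now know $A_l=A_l'O_l^T$ for $l\le L-6$. The equations $(\Gamma_l(s,t))_{s\in I_l}=A_l\,\Pi_lF_t$ give $\Pi_lF_t$ for these $l$ and all $t\le N$.

**Step 5: the remaining constant factor in degree.** Suppose that $\Pi_lF_t$ is known for all $l\le n$ and $t\le N$, where $n\ge N/40$. Then $F_t$ is completely known for $t\le n$. For $n<l\le\min(N,3n/2)$, the equations
$$\langle\Pi_lF_s,F_tF_u\rangle=\Theta_l(s,t,u)\qquad(t,u\le n)$$
form a linear system for $\Pi_lF_s$. It is well conditioned by Proposition 5(a). Starting from $n=L-6$, at most ten rounds reach $N$.

The algorithm thus has a bounded number of stable stages. Lemma 1 converts its output to $\hat f$. Taking $\xi=\varepsilon Z^{-C}$ and $j=3$ in (3) proves the upper bound.

**Optimality of $\sigma^6$.** Take $f_0=0$ and fix $N$ and $\delta$. Obtain $f'$ from $f$ by changing the sign of $\Pi_NF_N$. This preserves the law of $f$, the means $\langle F_s,1\rangle$, and every $\Gamma_l$. A noiseless image is determined linearly by the values of the $F_n$ on its great circle. So, by (7), the images of $f$ and $f'$ have the same first two moments.

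For a fixed finite-dimensional projected orbit model, equality of two moments implies that the Kullback–Leibler divergence per image is $O(\sigma^{-6})$ [7, Theorem 2.2(b)]. Thus $o(\sigma^6)$ images cannot distinguish $f$ from $f'$.

An orthogonal map fixing $F_1$ and $F_2$ fixes $b,Qb,Q^2b$, so it is almost surely the identity. Hence $\operatorname{dist}(f,f')>0$ almost surely. Choose $\varepsilon$ so that this distance exceeds $2\varepsilon$ with probability at least $0.9$. Then every estimator using $o(\sigma^6)$ images succeeds with probability at most $0.55+o(1)$. ∎

The next two consequences address the high- and infinite-dimensional questions raised in [7]. Dimension-explicit rates for the simpler problem on the circle were obtained in [5].

**Corollary 6.** Assume uniform orientations in the ball model.

(a) If $f_0$ is a polynomial of degree at most $N$, then with probability at least $1-\beta$ the following holds for all $\sigma>0$. In the model of polynomials of degree at most $N$, the Fisher information at $f$ is at least $Z^{-C}/(1+\sigma^6)$ in every unit direction normal to the orbit.

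(b) Suppose $\|f_0-(f_0)_{\le N}\|=O(N^{-s})$ for some $s>0$. Let $f=f_0+\delta\sum_{n\ge0}(n+1)^{-\alpha}\gamma_n$, where $\alpha>3/2$ and the $\gamma_n$ are independent standard Gaussians in the spaces of degree-$n$ orthogonal polynomials on $\mathbb B$. Then a polynomial-time estimator satisfies
$$\operatorname{dist}(\hat f,f)\le C'\big((1+\sigma^6)/n_{\rm im}\big)^{c'}$$
with probability at least $0.9$, where $C',c'>0$ do not depend on $\sigma$ or $n_{\rm im}$.

*Proof.* (a) The reconstruction is stable at $f$ and exact near $f$. So the derivative of the moment vector in a unit normal direction has norm at least $Z^{-C}$. Apply the Cramér–Rao inequality to the statistics of §2.4.

(b) For each $N$, split off from $f$ an independent smoothing of size $\delta(N+1)^{-\alpha}$ and condition on the rest. With probability $0.95$, the rest has bounded norm and $\|f-f_{\le N}\|=O(N^{-\min(s,\alpha-3/2)})$. Rescale and apply Theorem A with $\beta=0.05$, $\varepsilon=1/N$, and $N$ a small power of $n_{\rm im}/(1+\sigma^6)$. ∎

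## 5. Proof of Theorem B

Consider functions on $\Omega$ that are polynomials of degree $O(N)$ on each sphere. By the coverage assumption, their $L^2(\nu)$ norm, uniform $L^2$ norm and supremum norm agree up to factors $Z^C$.

Choose one uniformly random direction in each image. By §2.4, we can then estimate the $\nu$-integral of every product of at most $4k$ blocks. By (3), it suffices to recover the molecules stably from these integrals. Assume Proposition 5(b).

**Step 1: construct the polynomial spaces.** Let $d\in\{D,D+1\}$. The $\nu$-Gram matrix of the products in Proposition 5(b) has rank $\dim\mathbf P_d$, and its nonzero eigenvalues are at least $Z^{-C}$. Take the top $\dim\mathbf P_d$ eigenvectors of its estimate. The corresponding combinations of products lie *exactly* in $\mathbf P_d$, and they form a well-conditioned basis. Fix these bases.

The space $E=\mathbf P_D\oplus\mathbf P_{D+1}$ consists of all functions of degree at most $D+1$ on each sphere. We represent its elements by their coordinates in the fixed basis. We do not yet know them as functions on $\Omega$. But we can stably compute the $\nu$-integral of a product of up to four of them, and of the product of one of them with a block. The remaining steps use only these integrals.

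**Step 2: find the constant and linear functions.** For $j\in\{0,1\}$, define a quadratic form on $E$ by
$$\mathcal Q_j(u)=\sum_e\operatorname{dist}_{L^2(\nu)}(ue,\mathbf P_{D+j})^2,$$
where $e$ runs over the basis of $\mathbf P_D$. This form is stably computable.

Up to factors $Z^C$, it equals the same expression formed with the uniform measure and an orthonormal basis. That form splits over the $K$ spheres and is rotation invariant. So it is diagonal in harmonic degree, and scalar on each copy of $H_l$.

The scalar is zero for $l=j$. For $l\ne j$, the space $H_{D+l}$ is orthogonal to $\mathcal P_{D+j}$. By (2), the scalar is then at least $J(D,D+l,l)\ge cN^{-2}$.

Hence $\ker\mathcal Q_j=\mathbf P_j$, with a spectral gap of at least $Z^{-C}$. We obtain $\mathbf P_0$ and $\mathbf P_1$ stably.

**Step 3: separate the molecules.** The space $\mathbf P_0$ is spanned by the indicators $1_a$ of the spheres. Let $\nu_a\in[\lambda,1]$ be their masses. Let $u$ be a standard Gaussian element of $\mathbf P_0$ for the $\nu$ inner product.

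The $K$ values of $u$ are independent $N(0,1/\nu_a)$ variables, so whp they are $Z^{-C}$-separated. They are the eigenvalues of multiplication by $u$ on $\mathbf P_0$. The unit eigenvectors are $e=\pm1_a/\sqrt{\nu_a}$. So we recover each $1_a=(\int e\,d\nu)\,e$ stably.

**Step 4: find Cartesian coordinates.** Fix $a$. On $\mathbf P_1$, multiplication by $1_a$ is an orthogonal projection of rank three. A $\nu$-orthonormal basis of its range has the form $z=1_a\,Ax$, with $A$ an unknown well-conditioned $3\times3$ matrix.

Solve $z^T\Sigma z=1_a$ for a symmetric matrix $\Sigma$, by least squares in $L^2(\nu)$. This is well conditioned, because a quadratic form is determined by its values on the sphere. The solution is $\Sigma=(AA^T)^{-1}$. Therefore
$$u:=\Sigma^{1/2}z=1_a\,Ox\quad\text{for some }O\in O(3).$$
After changing coordinates on sphere $a$, we may assume $u_i=1_ax_i$.

**Step 5: find all harmonics at once.** Consider the following linear equations for a linear map $\Psi:W_N\to E$:
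$$\Psi(1)=1_a,\qquad \mathcal R_i(p):=\Psi(x_ip)-u_i\Psi(p)=0\quad(p\in W_{N-1},\ i=1,2,3).\tag{9}$$
They are solved by $\Psi(p)=1_a\,p$. We show that the system is well conditioned.

Fix $\omega\in\Omega$ and put $y=u(\omega)\in S^2\cup\{0\}$. For $p\in W_N$, let $\tilde p$ be its harmonic extension to the ball, and set
$$q_i(x)=\int_0^1\partial_i\tilde p\big(y+t(x-y)\big)\,dt .$$
Then $q_i\in W_{N-1}$ and $p=\tilde p(y)+\sum_i(x_i-y_i)q_i$. The maximum principle and Markov's polynomial inequality give $\|q_i\|\le N^C\|p\|$. For *any* linear map $\Psi$, it follows that
$$\Psi(p)(\omega)=\tilde p(y)\,\Psi(1)(\omega)+\sum_i\mathcal R_i(q_i)(\omega).$$
Using the equivalence of norms, we get $\|\Psi\|\le Z^C(\|\Psi(1)\|+\sum_i\|\mathcal R_i\|)$, as required.

The normal equations for (9) in $L^2(\nu)$ involve products of at most four elements of $E$. So $\Psi$ is stably computable.

**Step 6: read off the molecule.** For each block $F$, minimize $\|\Psi(p)-F\|_{L^2(\nu)}$ over $p\in W_N$. This problem is well conditioned. Since $\Psi(p)$ vanishes off sphere $a$, the minimizer is the restriction of $F$ to that sphere.

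We have recovered all blocks of molecule $a$ in one common coordinate system. Doing this for each $a$, and applying (3) with $j=4k$, proves the theorem. ∎

## 6. Proof of Theorem C

Write $W=W_N$. In this section, "moments" means image moments of order at most three. They are $O(3)$-invariant, since $-I$ acts on images as an in-plane rotation.

For $F=(F_1,F_2,F_3)\in W^3$ and a further shell $G\in W$, let $\Phi_F(G)$ list the moments of $(F,G)$ that are linear in $G$.

**Lemma 7.** For generic $F\in W^3$, only finitely many orbits have the same moments as $F$, and $\Phi_F$ is injective.

*Proof.* For $h\in W$, let $h[q]$ be the $q$-th Fourier coefficient of $\phi\mapsto h(g_1\cos\phi+g_2\sin\phi)$. It involves only the components $\Pi_lh$ with $l\ge|q|$.

View $h\in H_l$ as a homogeneous harmonic polynomial. Then $h[l]=h(\zeta)$, where $\zeta=(g_1-ig_2)/2$ satisfies $\zeta\cdot\zeta=0$. For $h'\in H_q$ and $h''\in H_{l-q}$, it follows that $h'[q]\,h''[l-q]=(\Pi_l(h'h''))[l]$. By Schur's lemma, for $h\in H_l$,
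$$\mathbb E\big[h[-l]\,h'[q]\,h''[l-q]\big]=c_l\langle h,h'h''\rangle,\qquad c_l>0.$$

Consider the moments
$$\mathbb E\,F_s[0],\qquad\mathbb E\,F_s[-1]F_t[1],\qquad\mathbb E\,F_s[-l]F_t[q]F_u[l-q]\quad(1\le q<l\le N).$$
Scale every degree-$j$ harmonic component by $\epsilon^j$. Divide these moments by $1$, $\epsilon^2$ and $\epsilon^{2l}$ respectively, and let $\epsilon\to0$. Up to nonzero constants, they converge as polynomials to
$$\langle F_s,1\rangle,\qquad\langle\Pi_1F_s,\Pi_1F_t\rangle,\qquad\langle\Pi_lF_s,\ \Pi_qF_t\,\Pi_{l-q}F_u\rangle .\tag{10}$$
Rank is lower semicontinuous, and minors are polynomials. So a lower bound on a generic rank can be checked for (10) at a single complex point.

Restrict harmonic polynomials to the cone $\zeta=(X^2-Y^2,\ i(X^2+Y^2),\ 2XY)$. This identifies $H_l\otimes\mathbb C$ with the binary forms of degree $2l$. It turns the top harmonic component of a product into the product of forms. For $q\ge1$, choose
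$$\Pi_qF_1=X^{2q},\qquad\Pi_qF_2=Y^{2q},\qquad\Pi_qF_3=X^{2q-1}Y.$$
For $q=1$ these form a basis. For each $l\ge2$, the products in (10) include every monomial of degree $2l$.

The Jacobian of (10) is block triangular in $l$. Its diagonal blocks have rank $3$ for $l=0$, rank $6$ for $l=1$, and rank $3(2l+1)$ for $l\ge2$. So the moment map has generic rank $3\dim W-3$, which is the codimension of a generic orbit. Invariant polynomials with this property have generic level sets consisting of finitely many orbits ([2, Theorem 4.9]; see [7, Lemmas A.2 and A.3]).

Finally, replace $F_s$ by $G$ in (10). At the chosen point, the resulting linear map of $G$ is injective. Hence $\Phi_F$ is generically injective. ∎

Fix such an $F$, and let $F'$ represent one of the finitely many orbits with the same moments. Suppose that, for a set of $G$ of positive measure, there is $G'$ such that $(F',G')$ and $(F,G)$ have the same moments. We show that $F'$ lies in the $O(3)$-orbit of $F$.

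The equation $\Phi_{F'}G'=\Phi_FG$ is solvable for a spanning set of $G$. So the range of $\Phi_{F'}$ contains that of $\Phi_F$, which has dimension $\dim W$. Hence $\Phi_{F'}$ is injective, and $G'=UG$ for a fixed linear map $U$.

The moments of $(F',UG)$ and $(F,G)$ are polynomials in $G$ that agree on a set of positive measure. They therefore agree for all $G$. Using (7), we get
$$\textstyle\int UG=\int G,\qquad\|\Pi_lUG\|=\|\Pi_lG\|,\qquad\int(UG)^3=\int G^3,\qquad\langle F'_s,UG\rangle=\langle F_s,G\rangle .$$

The first two identities show that $U1=1$ and that $U$ acts orthogonally on each $H_l$. Apply one element of $O(3)$ to both $F'$ and $UG$, so that $U$ becomes the identity on $H_1$.

Suppose that $U$ is the identity on $H_l$. Polarizing the third identity gives
$$\langle Uh,x_ih'\rangle=\langle h,x_ih'\rangle\qquad(h\in H_{l+1},\ h'\in H_l).$$
The vectors $\Pi_{l+1}(x_ih')$ span $H_{l+1}$, so $U$ is the identity on $H_{l+1}$. By induction, $U=I$. The fourth identity now gives $F'=F$.

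Since the list is finite, almost every fourth shell $G$ excludes every orbit on it other than that of $F$. Any molecule with the same moments can then be transformed so that its first three shells equal $F$. Injectivity of $\Phi_F$ determines each of its remaining shells.

The exceptional set of molecules is semialgebraic and has measure zero. It is therefore contained in a proper algebraic set. ∎

## References

1. A. Balanov, T. Bendory, D. Edidin, J. Katz, S. Kreymer, N. Sharon. *Provable method of moments for cryo-EM.* arXiv:2610.17892.
2. A. S. Bandeira, B. Blum-Smith, J. Kileel, J. Niles-Weed, A. Perry, A. S. Wein. *Estimation under group actions: recovering orbits from invariants.* arXiv:1712.10163. Numbering as quoted in [7].
3. T. Bendory, Y. Khoo, J. Kileel, O. Mickelin, A. Singer. *Autocorrelation analysis for cryo-EM with sparsity constraints.* arXiv:2209.10531.
4. A. Carbery, J. Wright. *Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$.* Math. Res. Lett. 8 (2001).
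5. Z. Dou, Z. Fan, H. Zhou. *Rates of estimation for high-dimensional multi-reference alignment.* arXiv:2205.01847.
6. D. Edidin, M. Satriano. *Orbit recovery for band-limited functions.* arXiv:2306.00155.
7. Z. Fan, R. R. Lederman, Y. Sun, T. Wang, S. Xu. *Maximum likelihood for high-noise group orbit estimation and single-particle cryo-EM.* arXiv:2107.01305.
8. A. B. Goncharov. *Integral geometry and three-dimensional reconstruction of randomly oriented identical particles from their electron microphotos.* Acta Appl. Math. 11 (1988).
9. Z. Kam. *The reconstruction of structure from electron micrographs of randomly oriented particles.* J. Theor. Biol. 82 (1980).
10. J. Kileel, O. Mickelin, A. Singer, S. Xu. *Two datasets are better than one: method of double moments for 3-D reconstruction in cryo-EM.* arXiv:2511.07438.
11. A. Liu, A. Moitra. *Algorithms from invariants: smoothed analysis of orbit recovery over $SO(3)$.* arXiv:2106.02680.
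12. P. Petrushev. *Approximation by ridge functions and neural networks.* SIAM J. Math. Anal. 30 (1998).
13. N. Sharon, J. Kileel, Y. Khoo, B. Landa, A. Singer. *Method of moments for 3-D single particle ab initio modeling with non-uniform distribution of viewing angles.* Inverse Problems 36 (2020).
14. G. W. Stewart, J.-G. Sun. *Matrix Perturbation Theory.* Academic Press, 1990.
15. J. A. Tropp. *User-friendly tail bounds for sums of random matrices.* Found. Comput. Math. 12 (2012).
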